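\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\def\Res{{\rm Res}}
\def\Cl{{\rm Cl}}
\def\Nm{{\rm Nm}}
\def\disc{{\rm disc}}
\def\adj{{\rm adj}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fq{{\mathfrak q}}
\def\one{{\mathbf 1}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ol{\overline}

\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Secondary terms in the counting functions of quartic fields:\\ uniformity in the local conditions}
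\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count quartic fields of discriminant up to $X$ with prescribed splitting types at the primes dividing a squarefree integer $m$, uniformly in $m$. We prove that the smoothed count is the sum of the two main terms found by Shankar and Tsimerman and an error of $O(X^{4/5+\epsilon}m^{6/5})$. Their error was $O(X^{13/16+\epsilon})$, for fixed $m$. We then prove that the primary term gives the number of $S_4$-fields with a power saving error, for arbitrary local conditions, whenever $m\leq X^{1/2-\epsilon}$. The range known before was $m\leq X^{1/12-\epsilon}$.

For the second result we develop a form of Burgess's method for the Frobenius class of a pair of ternary quadratic forms. It gives cancellation in boxes whose side is just above the sixth root of the modulus.
\end{abstract}

\part{Introduction}

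\section{Statements of the results}

How do the primes dividing a squarefree integer $m$ split in a typical number field of given degree and discriminant at most $X$? For fixed $m$ and degrees $3$, $4$ and $5$, this was answered by Davenport--Heilbronn \cite{DH} and Bhargava \cite{B4,B5}. Applications to $L$-functions and to class groups need $m$ to grow with $X$. For quadratic fields, see Taniguchi \cite{Tan}. For cubic fields with prescribed splitting types, Bhargava--Taniguchi--Thorne \cite{BTT} obtain two main terms and an error of $O(X^{2/3+\epsilon}m^{2/3})$.

This article treats quartic fields. Let $S$ be a finite set of places of $\Q$, and let $\Sigma=(\Sigma_v)_{v\in S}$, where $\Sigma_v$ is a set of \'etale quartic $\Q_v$-algebras. For $v\notin S$ we let $\Sigma_v$ contain every algebra. For a smooth compactly supported $\psi:\R_{\geq0}\to\R_{\geq0}$, put
\[
N_\Sigma(\psi,X):=\sum_K\psi\Bigl(\frac{|\Delta(K)|}{X}\Bigr),\qquad N_\Sigma(X):=\#\{K:|\Delta(K)|\leq X\},
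\]
where $K$ runs over the $S_4$-quartic fields with $K\otimes\Q_v\in\Sigma_v$ for all $v$.

Shankar and Tsimerman \cite[Theorem 1]{ST1} expanded the smoothed count of quartic fields in $X$, $X^{5/6}\log X$ and $X^{5/6}$, with an error of $O(X^{13/16+\epsilon})$. In \cite[Theorem 1]{ST2} they determined the coefficients for every $\Sigma$:
\begin{equation}\label{eq:ST}
N_\Sigma(\psi,X)=C_1(\Sigma)\wt\psi(1)X+C_{5/6}(\Sigma)\wt\psi(5/6)X^{5/6}+O_{\Sigma,\psi,\epsilon}(X^{13/16+\epsilon}).
\end{equation}
Here $\wt\psi$ is the Mellin transform, $C_{5/6}(\Sigma)$ is an explicit combination of two Euler products, and
\begin{equation}\label{eq:C1}
C_1(\Sigma)=\frac12\Bigl(\sum_{K\in\Sigma_\infty}\frac1{\#\Aut(K)}\Bigr)\prod_p\Bigl(1-\frac1p\Bigr)\sum_{K\in\Sigma_p}\frac{|\Delta(K)|_p}{\#\Aut(K)}.
\end{equation}

We lower the exponent in \eqref{eq:ST} and allow $\Sigma$ to vary. Let $m$ be the product of the primes in $S$. Let $\fq:=\prod_{p\mid m}p^{c_p}$, where $c_p=6$ if $\Sigma_p$ is a union of splitting types and $c_p=8$ otherwise.

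\begin{Theorem}\label{thm:main}
For all $\Sigma$ and all $X\geq1$, we have
\[
N_\Sigma(\psi,X)=C_1(\Sigma)\wt\psi(1)X+C_{5/6}(\Sigma)\wt\psi(5/6)X^{5/6}+O_{\psi,\epsilon}\bigl(X^{4/5+\epsilon}\fq^{1/5}\bigr),
\]
where the implied constant does not depend on $\Sigma$. The same holds for the count of all quartic fields satisfying $\Sigma$, once the density of the $D_4$-fields is added to $C_1(\Sigma)$.
\end{Theorem}

Earlier uniform counts of quartic fields see only the primary term. Cho--Kim \cite{CK}, extending work of Yang, obtained a polynomial dependence on $m$. For splitting types, Ellenberg--Pierce--Wood \cite{EPW} obtained the error $O(X^{23/24+\epsilon}m^{1/2+\epsilon})$, which is nontrivial for $m<X^{1/12-\epsilon}$. Taniguchi--Thorne \cite{TT2} treat divisibility of the discriminant on average over $m$. For splitting types, Theorem \ref{thm:main} is nontrivial for $m<X^{1/6-\epsilon}$. This is the P\'olya--Vinogradov range, since the fields correspond to lattice points in a box of side about $X^{1/12}$. Our second result triples that exponent.

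\begin{Theorem}\label{thm:range}
For every $\eta>0$ there is a $\delta>0$ such that
\[
N_\Sigma(X)=C_1(\Sigma)X+O_\eta(X^{1-\delta})
\]
for every collection $\Sigma$ with $m\leq X^{1/2-\eta}$.
\end{Theorem}

The source of Theorem \ref{thm:range} is a bound for short sums. Let $V$ be the space of pairs of ternary quadratic forms. An element $x\in V(\F_q)$ with $\Delta(x)\neq0$ cuts out four points of the plane, which Frobenius permutes. For a character $\chi$ of $S_4$, let $\chi(x)$ be its value on this permutation, and put $\chi(x)=0$ if $\Delta(x)=0$. Given a squarefree $n$ prime to $6$ and a nontrivial irreducible character $\chi_p$ of $S_4$ for each $p\mid n$, we write $\chi_n(x):=\prod_{p\mid n}\chi_p(x\bmod p)$.

\begin{Theorem}\label{thm:short}
For every $\eta\in(0,1]$ there is a $\delta>0$ with the following property. Let $N^{3/2}\leq n\leq N^{6-\eta}$. Let $w:V(\Z)\to\C$ be bounded by $1$ and periodic modulo an integer $r\leq N^\delta$. Let $\mathcal C\subset[-N,N]^{12}$ meet every line parallel to an axis in at most $c_0$ intervals. Then
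\[
\sum_{x\in\mathcal C\cap V(\Z)}w(x)\chi_n(x)\ll_{\eta,c_0}N^{12-\delta}.
\]
\end{Theorem}

\begin{Remark}{\rm
\begin{itemize}
\item[(a)] For splitting types, the error in Theorem \ref{thm:main} is smaller than $X^{5/6}$ when $m<X^{1/36-\epsilon}$.
\item[(b)] If $\Sigma_\infty$ is nonempty and each $\Sigma_p$ contains an unramified algebra, then $C_1(\Sigma)\gg m^{-\epsilon}$, and Theorem \ref{thm:range} is an asymptotic formula. Its range equals the one that \cite{BTT} gives for cubic fields.
\item[(c)] For a Dirichlet character modulo $p$ evaluated at a general form in twelve variables, the Burgess bound of Pierce--Xu \cite{PX} requires $N>p^{6/13+\epsilon}$. The exponent $1/6$ comes from the special structure of $V$.
\item[(d)] We expect Theorem \ref{thm:range} to hold for $m$ up to any fixed power of $X$, but we cannot prove this. Our $\delta$ is small, so Theorem \ref{thm:range} does not detect the secondary term. We also do not remove the smoothing from Theorem \ref{thm:main}.
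\end{itemize}
}\end{Remark}

\section{Outline of the proofs}

\subsection{Proof strategy: Theorem \ref{thm:main}}

Shintani zeta functions count quartic rings, and we must sieve to maximal orders. As in \cite{ST1}, we first remove the subrings of index $p$, using a function with small Fourier transform. In \cite{ST1} the exponent $13/16$ comes from the Fourier transform of the function that remains.

We never transform that function. A test function at $p$ enters the zeta function only through one local integral for each quartic $\Q_p$-algebra. We may therefore replace the remainder by a combination of characteristic functions of \emph{maximal} orbits, with coefficients depending on the complex variable. These functions have much smaller Fourier transforms. They also impose the conditions in $\Sigma$, so the same estimates give the uniformity.

\subsection{Proof strategy: Theorems \ref{thm:range} and \ref{thm:short}}

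Following Burgess \cite{Bu} and Karatsuba \cite{Ka}, we cover the box by short progressions $x+ty$. We take $y=(y_1u_3^2,y_2u_3^2)$, which gives about $N^{14}$ pairs $(x,y)$. Each pair defines a quartic cover of the $t$-line with only four finite branch points. Modulo $n$, the sum along the progression thus depends only on a point $z$ in a four-dimensional space. A moment argument of Xu \cite{Xu} shows that the sum cancels for all but about $n^2$ points $z$.

It remains to see that the pairs $(x,y)$ give many more than $n^2$ points. We count coincidences by means of lattices, in the spirit of Konyagin \cite{Ko}. The restriction of $x$ to the line $u_3=0$ determines an ideal class of a quadratic field, and the lattices are governed by the square and the cube of this class. Genus theory and the Davenport--Heilbronn theorem show that little is lost in passing to these powers.

\subsection*{Outline of the paper}

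Part II recalls the parametrization and proves a convexity bound. Part III proves Theorem \ref{thm:main}. In Part IV we bound complete sums in \S\ref{sec:complete}, count coincidences in \S\ref{sec:coll}, and prove Theorems \ref{thm:range} and \ref{thm:short} in \S\ref{sec:final}. Throughout, $\epsilon>0$ is arbitrarily small and may change from line to line. No implied constant depends on $p$ or on $\Sigma$ unless we say so.

\part{Setup}

\section{Preliminaries}

\subsection{Quartic rings}

Write $x\in V$ as a pair $(A,B)$ of forms in $u_1,u_2,u_3$ with coefficients $a_{ij},b_{ij}$. Let $G\subset\GL_2\times\GL_3$ be defined by $\det g_2\det g_3=1$. Every element of $\GL_2\times\GL_3$ acts on $V$ as some element of $G$ does. The cubic resolvent of $x$ is $\Res(x)=4\det(A\xi_1-B\xi_2)$, and $\Delta(x)$ is its discriminant.

We use the following results of Bhargava \cite{B3} and Wood \cite{Wo}. Over a principal ideal domain $R$, the $G(R)$-orbits on $V(R)$ correspond to quartic rings $Q$ with a cubic resolvent ring $C$. Discriminants and automorphism groups are preserved, and $C$ is the ring of $\Res(x)$. The element $x$ is the resolvent map $Q/R\to C/R$, and
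\begin{equation}\label{eq:wedge}
1\wedge\alpha\wedge\beta\wedge\alpha\beta=x(\alpha)\wedge x(\beta)\qquad(\alpha,\beta\in Q).
\end{equation}
If the scheme $A=B=0$ is finite over $R$, then $Q$ is its coordinate ring. An order over $\Z_p$ that is not of the form $\Z_p+pQ'$ has exactly one resolvent. The \emph{index} of $x$ is the index of $Q$ in its maximal order.

An \'etale quartic $\Q_p$-algebra is \emph{overramified} if its splitting type is $(1^21^2)$, $(2^2)$ or $(1^4)$. Each of the other eight types is a single orbit in $V(\F_p)$. If $p\geq5$ and $K$ is not overramified, then $K$ and its cubic resolvent algebra have the same discriminant, so the resolvent ring of $\O_K$ is maximal.

Let $a_k(K)$ be the number of pairs $(Q,C)$ with $Q$ of index $p^k$ in $\O_K$. We quote two bounds from \cite[\S11.1]{ST1}, where they are deduced from work of Nakagawa \cite{Na} and Bhargava \cite{B4}. First,
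\begin{equation}\label{eq:nak}
a_k(K)\ll p^{k/2+k\epsilon}.
\end{equation}
Second, for squarefree $q$ and \'etale quartic $\Q$-algebras $K$,
\begin{equation}\label{eq:unif}
\#\{K:|\Delta(K)|\leq X,\ K\mbox{ is overramified at every }p\mid q\}\ll X^{1+\epsilon}/q^2.
\end{equation}

\subsection{Local integrals}

Let $K$ be an \'etale quartic $\Q_p$-algebra, let $x_K$ correspond to $\O_K$, and let $\one_K$ be the characteristic function of $G(\Z_p)x_K$. For a Schwartz function $\phi$ on $V(\Q_p)$, put
\[
Z(\phi,K,s):=\int_{G(\Q_p)}\phi(gx_K)\,|\Delta(gx_K)/\Delta(x_K)|_p^s\,dg,
\]
where $G(\Z_p)$ has volume $1$. If $\phi$ is $G(\Z_p)$-invariant and supported on $V(\Z_p)$, this is the sum of $\phi(Q,C)[\O_K:Q]^{-2s}$ over the pairs with $Q\subset\O_K$. Writing $\one$ for the characteristic function of $V(\Z_p)$, we get $Z(\one,K,s)=\sum_ka_k(K)p^{-2ks}$. Also $Z(\one_{K'},K,s)$ is $1$ if $K'\cong K$, and $0$ otherwise.

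Put $u(K)=p^{-2}$ if $K$ is overramified and $u(K)=1$ otherwise, and define
\[
\|\phi\|:=\sum_Ku(K)Z(|\phi|,K,1).
\]
This is the integral of $|\phi|$ against a positive measure. By the change of variables in \cite[\S3.3]{ST1}, we have $\int|\phi|\asymp\sum_K|\Delta(K)|_pZ(|\phi|,K,1)$. For $p\geq5$ it follows that
\begin{equation}\label{eq:compare}
\int|\phi|\ll\|\phi\|\ll p^2\int|\phi|.
\end{equation}

We take Fourier transforms with respect to the trace pairing, for which $V(\Z_p)$ is self-dual when $p$ is odd. Let $p\geq5$, and let $\phi$ be a $G(\Z_p)$-invariant function on $V(\Z_p)$ that is defined modulo $p^2$. We say that $\phi$ has \emph{type} $(\alpha,\beta)$ if $\|\phi\|\ll p^\alpha$ and $\|\wh\phi\|\ll p^\beta$.

\subsection{A convexity bound for Shintani zeta functions}

Let $\phi=\prod_p\phi_p$ be $G(\wh\Z)$-invariant, with $\phi_p=\one$ for almost all $p$. Since $G$ has class number one, the Shintani zeta functions of $\phi$ can be written as
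\[
\xi_i(\phi,s)=\sum_K\frac{|\Delta(K)|^{-s}}{\#\Aut(K)}\prod_pZ(\phi_p,K\otimes\Q_p,s),
\]
where $K$ runs over the \'etale quartic $\Q$-algebras with $i$ complex places. Put
\[
\wp(s):=(s-1)^4(s-5/6)^2(s-3/4)^2.
\]
By the theory of Sato--Shintani \cite{SS,Ki} (see \cite[\S3.4]{ST1}), the function $\wp(s)\xi_i(\phi,s)$ is entire and of finite order in vertical strips, and
\[
\xi_i(\phi,1-s)=\sum_j\Gamma_{ij}(s)\xi_j(\wh\phi,s).
\]
The $\Gamma_{ij}$ do not depend on $\phi$, and they have polynomial growth on vertical lines in ${\rm Re}(s)>1$. We write $s=\sigma+it$ and $\sigma'=\min(\sigma,1)$.

\begin{proposition}\label{prop:convex}
Let $T$ be a finite set of primes $p\geq5$, and for $p\in T$ let $\phi_p$ have type $(\alpha_p,\beta_p)$ with $|\alpha_p|,|\beta_p|\leq13$. Let $\phi_2$ and $\phi_3$ be sums of distinct functions $\one_K$, and let $\phi_p=\one$ for all other $p$. Then for $0\leq\sigma\leq2$,
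\[
\wp(s)\xi_i(\phi,s)\ll_\epsilon(1+|t|)^{O(1)}\prod_{p\in T}p^{\alpha_p\sigma'+\beta_p(1-\sigma')+\epsilon}.
\]
\end{proposition}

\begin{proof}
Let $\sigma\geq1+\epsilon$. By \eqref{eq:nak}, the product of the factors at $p\notin T$ is $O(1)$. Sort the algebras $K$ by the set of $p\in T$ at which they are overramified. Then \eqref{eq:unif} gives $\xi_i(\phi,s)\ll\prod_{p\in T}\|\phi_p\|$. Since $\wh\phi_p$ is supported on $p^{-2}V(\Z_p)$, the same argument gives $\xi_j(\wh\phi,1+\epsilon+it)\ll\prod_{p\in T}p^{24\epsilon}\|\wh\phi_p\|$. The functional equation turns this into a bound on the line $\sigma=-\epsilon$. We conclude by the Phragm\'en--Lindel\"of principle.
\end{proof}

\part{The Sieve}

\section{Local estimates}

In this section $p\geq5$.

\subsection{Subrings of index $p$}

Let $x\in V(\Z_p)$. Its reduction defines a pencil of conics, with members indexed by $\P^1(\F_p)$. Let $\vartheta(x)$ be the number of pairs consisting of a member and a rational line on which it vanishes. Let $\vartheta'(x)$ be the number of pairs consisting of a member and a point of $\P^2(\F_p)$ in its kernel.

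\begin{lemma}\label{lem:theta}
The function $\vartheta$ has type $(0,3)$. Moreover,
\[
Z(\one,K,s)-p^{-2s}Z(\vartheta,K,s)=1+e_K(s),
\]
where for $\sigma\geq4/5$ the function $e_K$ is holomorphic, and is $O(p^{-11/5+\epsilon})$ if $K$ is overramified and $O(p^{-14/5+\epsilon})$ otherwise.
\end{lemma}

\begin{proof}
Let $x$ have algebra $K$ and index $p^k$. We make three observations.

(i) If $A$ and $B$ are independent modulo $p$, then each member contains at most two lines and at most two members have rank one, so $\vartheta,\vartheta'\ll p$. If they span a space of dimension one, then $k\geq3$ and $\vartheta,\vartheta'\ll p^2$. If both vanish, then $k\geq6$ and $\vartheta,\vartheta'\ll p^3$. In all cases $\vartheta(x),\vartheta'(x)\ll p^{\max(1,k-1)}$.

(ii) A sublattice of index $p$ in $Q$ containing $1$ corresponds to a line in $\P^2(\F_p)$. By \eqref{eq:wedge}, it is a ring exactly when some member vanishes on that line. If two members vanish there, then $\Res(x)\equiv0$. So when $\Res(x)\not\equiv0$, the number $\vartheta(x)$ counts the subrings of index $p$, and it is at most $6$. This applies when $k=0$, since $p^4\nmid\Delta(K)$. It also applies when $k=1$ and $K$ is not overramified, since $C$ then has index $p$.

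(iii) A member of rank at most one makes $C$ nonmaximal. So $\vartheta'(x)\leq3$ when $k=0$ and $K$ is not overramified.

Together with \eqref{eq:nak}, these give $\|\vartheta\|,\|\vartheta'\|\ll1$. Now $\vartheta$ is the sum of the characteristic functions of the $G(\Z_p)$-translates of the lattice $a_{11}\equiv a_{12}\equiv a_{22}\equiv0$. This lattice has volume $p^{-3}$. Multiplying $A$ by $p$ multiplies $\Delta$ by $p^6$, and it takes the dual lattice to the lattice $a_{13}\equiv a_{23}\equiv a_{33}\equiv0$. The latter has the same number of translates, and they sum to $\vartheta'$. Hence $\|\wh\vartheta\|=p^3\|\vartheta'\|\ll p^3$.

Let $b_k$ be the sum of $\vartheta$ over the pairs of index $p^{k-1}$. By (ii) we have $a_1=b_1\leq6$, so
\[
e_K(s)=\sum_{k\geq2}(a_k-b_k)p^{-2ks}.
\]
For $k\geq3$, (i) and \eqref{eq:nak} give $a_k,b_k\ll p^{(3k-5)/2+k\epsilon}$, and these terms contribute $O(p^{-14/5+\epsilon})$. Likewise $a_2,b_2\ll p^{1+\epsilon}$, which settles the overramified case.

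Suppose that $K$ is not overramified. Then $b_2\leq36$ by (ii), and at most $b_2$ orders of index $p^2$ lie in an order of index $p$. Any other order of index $p^2$ contains $p\O_K$, by Nakayama's lemma, and so gives a two-dimensional subalgebra of $\O_K\otimes\ol\F_p$. Such a subalgebra is generated by an idempotent or by an element of square zero. The elements of square zero span at most a line. Hence $a_2\ll1$, and the term $k=2$ is $O(p^{-16/5})$.
\end{proof}

\subsection{Maximal orbits}

\begin{lemma}\label{lem:types}
Let $\phi$ be a $G(\Z_p)$-invariant function on $V(\Z_p)$, defined modulo $p^2$, with $|\phi|\leq1$.
\begin{itemize}
\item[{\rm(a)}] If $\phi$ is supported on elements that are nonmaximal or overramified, it has type $(-2,13)$.
\item[{\rm(b)}] If $\phi$ is defined modulo $p$, it has type $(0,6)$.
\item[{\rm(c)}] Every $\one_K$ is defined modulo $p^2$. If $K$ is not overramified, then $\one_K$ has type $(0,8)$.
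\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:nak} and $a_1\leq6$ we have $\|\phi\|\ll p^{-2}$, and so $\int|\phi|^2\ll p^{-2}$. The support of $\wh\phi$ has volume at most $p^{24}$, so $\int|\wh\phi|\ll p^{11}$. Now apply \eqref{eq:compare}.

For (b) and (c) we need normal forms modulo $p$. An element of type $(1^211)$, $(1^22)$ or $(1^31)$ has one multiple point, and exactly one member of its pencil is singular there. Take these to be $[1:0:0]$ and $B$. Then
\begin{equation}\label{eq:normal}
A\equiv u_1(a_{12}u_2+a_{13}u_3)+A_0(u_2,u_3),\qquad B\equiv B_0(u_2,u_3).
\end{equation}
The type is $(1^211)$ or $(1^22)$ exactly when $B_0(a_{13},-a_{12})\,\disc(B_0)\not\equiv0$, and the square class of $\disc(B_0)$ decides which. For type $(1^31)$ we also take the tangent line of $A$ to be $u_3=0$. The conditions are then
\begin{equation}\label{eq:normal3}
a_{12}\equiv b_{22}\equiv0,\qquad a_{13}a_{22}b_{23}\not\equiv0.
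\end{equation}

(b) Clearly $\|\phi\|\ll1$. Put $\Phi(y):=\wh\phi(y/p)$, an invariant function on $V(\F_p)$. Then $\|\wh\phi\|=p^{12}\|\Phi\|$ and $\sum_y|\Phi(y)|^2\leq1$. The five nonsingular orbits have $\gg p^{12}$ elements each, so $\Phi\ll p^{-6}$ on them.

Next we sum over subspaces, as in \cite{TT1}. For any subspace $W$, the sum $\sum_{y\in W}\Phi(y)$ is the average of $\phi$ over $W^\perp$, so it has absolute value at most $1$. Each of the three orbits above contains the complement of at most three proper subspaces in a subspace of dimension six. For the first two orbits, let $B_0$ in \eqref{eq:normal} run over the multiples of a fixed form. For the third, use \eqref{eq:normal3}. Inclusion and exclusion gives $\Phi\ll p^{-6}$ on these orbits too.

Let $\phi_0$ be the characteristic function of the rest of $V(\F_p)$. Part (a) applies to it. By the Cauchy--Schwarz inequality and \eqref{eq:compare},
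\[
\|\Phi\phi_0\|^2\leq\|\phi_0\|\cdot\|\Phi^2\|\ll p^{-2}\cdot p^2\cdot p^{-12}.
\]
Hence $\|\Phi\|\ll p^{-6}$.

(c) The ring $Q/p^2Q$ determines whether $Q$ is maximal. If it is, then $Q/p^2Q$ also determines the tame algebra $K$. This gives the first claim. For unramified $K$ the second claim follows from (b).

Otherwise, we split $\one_K$ into pieces according to the multiple point, the singular member and, for type $(1^31)$, the tangent line. Let $e\in\{2,3\}$ be the multiplicity. There are $O(p^{e+1})$ pieces, all equivalent to the one with reduction \eqref{eq:normal}. Near the multiple point, the conic $A=0$ is a smooth formal curve over $\Z_p$. In a suitable parameter $\tau$, the form $B$ restricts to a series $\sum c_i\tau^i$ with $c_0\equiv b_{11}\pmod{p^2}$ and $p\mid c_i$ for $i<e$. Modulo $p$ we have $c_2\equiv B_0(a_{13},-a_{12})$ if $e=2$, and $c_3\equiv-a_{22}b_{23}/a_{13}$ if $e=3$. The corresponding factor of $Q$ is maximal exactly when $p^2\nmid b_{11}$, and its fraction field is then $\Q_p((-b_{11}/c_e)^{1/e})$.

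So our piece is supported on a lattice, and on this lattice it depends only on the residues modulo $p$ of
\[
b_{11}/p,\ a_{12},\ a_{13},\ b_{22},\ b_{23},\ b_{33}\quad(e=2),\qquad\qquad b_{11}/p,\ a_{13},\ a_{22},\ b_{23}\quad(e=3).
\]
By Plancherel's formula, its Fourier transform has $L^1$-norm at most $p^3$ or $p^2$, respectively. In both cases $\int|\wh{\one_K}|\ll p^6$, and \eqref{eq:compare} completes the proof.
\end{proof}

\section{Executing the sieve}

\subsection{The Dirichlet series of \'etale algebras}

Let $D_\Sigma(s):=\sum_K|\Delta(K)|^{-s}/\#\Aut(K)$, summed over all \'etale quartic $\Q$-algebras satisfying $\Sigma$.

\begin{proposition}\label{prop:D}
The function $\wp(s)D_\Sigma(s)$ extends holomorphically to $\sigma>4/5$. For $4/5+\epsilon\leq\sigma\leq2$, it is $\ll_\epsilon(1+|t|)^{O(1)}\fq^{1/5}$.
\end{proposition}

\begin{proof}
For each $p$ we write the characteristic function of $\Sigma_p$ as a combination of $O(1)$ functions $K\mapsto Z(\phi,K,s)$. The \emph{cost} of a term $c(s)Z(\phi,K,s)$ with $\phi$ of type $(\alpha,\beta)$ is $|c(s)|p^{\alpha\sigma'+\beta(1-\sigma')}$. For $p=2,3$ we use $\phi=\sum_{K\in\Sigma_p}\one_K$.

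For $p\nmid6m$, Lemma \ref{lem:theta} gives
\[
1=Z(\one,K,s)-p^{-2s}Z(\vartheta,K,s)-\sum_{K'}e_{K'}(s)Z(\one_{K'},K,s).
\]
The second term costs at most $p^{3-5\sigma'}$. By Lemma \ref{lem:types}, each later term costs $O(p^{-11/5+\epsilon}\cdot p)$ or $O(p^{-14/5+\epsilon}\cdot p^{8/5})$, which is $O(p^{-6/5+\epsilon})$.

For $p\mid m$ with $p\geq5$, we again use $\sum_{K\in\Sigma_p}\one_K$. Since $13-15\sigma'\leq6(1-\sigma')$, its terms cost at most $p^{8(1-\sigma')}$. If $\Sigma_p$ is a union of splitting types, this sum is a function defined modulo $p$ minus the restriction of that function to nonmaximal elements. By parts (a) and (b) of Lemma \ref{lem:types}, these two terms cost at most $p^{6(1-\sigma')}$.

Multiply these identities over all $p$ and sum over $K$. For $\sigma>1$ everything converges absolutely, and $D_\Sigma(s)$ becomes a series of Shintani zeta functions with holomorphic coefficients. Multiply by $\wp(s)$ and apply Proposition \ref{prop:convex} with a small $\epsilon'>0$. The series is majorized by a constant times
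\[
(1+|t|)^{O(1)}\,\fq^{1-\sigma'+\epsilon'}\prod_p\bigl(1+O(p^{3-5\sigma'+\epsilon'}+p^{-6/5+\epsilon'})\bigr).
\]
For $\sigma\geq4/5+\epsilon$ and $\epsilon'<\min(\epsilon,1/10)$, the product converges uniformly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Call a smoothed count \emph{admissible} if it has the form
\[
XP_1(\log X)+X^{5/6}P_2(\log X)+O(X^{4/5+\epsilon}\fq^{1/5}),
\]
with polynomials $P_1,P_2$ depending on $\Sigma$ and $\psi$. By Mellin inversion and Proposition \ref{prop:D}, the count of all \'etale algebras satisfying $\Sigma$, weighted by $1/\#\Aut$, is admissible. We now remove the algebras that are not $S_4$-fields.

There are $O(X^{0.779})$ fields with group $A_4$, by \cite[Theorem 1.4]{BSTTTZ}. There are $O(X^{1/2+\epsilon})$ algebras whose Galois group is $C_3$, is $C_4$, or lies in the normal Klein four-group (see \cite{Ba} for the quartic fields). All of these may be ignored.

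Next consider the algebras $\Q\times K_3$, with $K_3$ a cubic field. By \cite[Theorem 1.3]{BTT}, the number of them that satisfy $\Sigma$ and have discriminant at most $X$ is $aX+bX^{5/6}+O(X^{2/3+\epsilon}E)$. Here $a,b\ll1$, and $E$ has a factor of at most $p^{2/3}$ for each union of splitting types and $p^{8/3}$ for each other condition. Thus $E\leq\fq^{1/3}$. The error is also trivially $O(X)$, so it is
\[
\ll X^{2/5}(X^{2/3+\epsilon}\fq^{1/3})^{3/5}\leq X^{4/5+\epsilon}\fq^{1/5}.
\]
By partial summation, this count is admissible.

The remaining algebras have the form $F(\sqrt\alpha)$, with $F$ an \'etale quadratic algebra. Up to the terms already ignored, their Dirichlet series is
\[
\sum_F\frac{|\Delta(F)|^{-2s}}{2\,\#\mu_2(F)}H_F(s),\qquad H_F(s):=\sum_\alpha\Nm(\mathfrak d_{F(\sqrt\alpha)/F})^{-s},
\]
where $\alpha$ runs over the classes in $F^\times/F^{\times2}$ for which $F(\sqrt\alpha)$ satisfies $\Sigma$. As in \cite{CDO}, we express $H_F$ through Hecke $L$-functions. The group $F^\times/F^{\times2}$ is its own annihilator in $\A_F^\times/\A_F^{\times2}$ under the Hilbert symbol, and we apply Poisson summation. At a prime $\mathfrak p\nmid2m$, the local weight is $1$ on the unit classes and $\Nm\,\mathfrak p^{-s}$ on the others. Its transform vanishes at ramified characters, and is $1+\chi(\mathfrak p)\Nm\,\mathfrak p^{-s}$ at an unramified $\chi$. Hence
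\[
H_F(s)=\sum_\chi c_\chi(s)\frac{L(s,\chi)}{\zeta_F(2s)},
\]
where $\chi$ runs over the characters of order at most $2$ that are unramified outside $2m\infty$. The $c_\chi$ are holomorphic and $O(m^\epsilon)$ for $\sigma\geq4/5$. By genus theory there are $O(|m\Delta(F)|^\epsilon)$ such $\chi$, and their conductors have norm $O(m^2)$. The convexity bound gives
\[
(s-1)^2H_F(s)\ll(1+|t|)^{O(1)}|m^2\Delta(F)|^{1/10+\epsilon}\qquad(4/5\leq\sigma\leq2).
\]
The sum over $F$ converges, so this count is admissible. The terms with $F$ a field count the $D_4$-fields, and their only pole is a simple one at $s=1$.

Thus $N_\Sigma(\psi,X)$ is admissible. Letting $X\to\infty$ with $\Sigma$ fixed, we read off $P_1$ and $P_2$ from \eqref{eq:ST}. Adding the $D_4$-fields back gives the statement about all quartic fields. $\Box$

\begin{corollary}\label{cor:sharp}
There is an absolute $\delta_0>0$ such that $N_\Sigma(X)=C_1(\Sigma)X+O(X^{1-\delta_0})$ whenever $\fq\leq X^{9/10}$.
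\end{corollary}

\begin{proof}
Theorem \ref{thm:main} with $X=\fq$ shows that $C_{5/6}(\Sigma)\ll\fq^{1/6+\epsilon}$. For $\psi$ supported in $[0,2]$, the proof shows that the implied constant in the theorem is $O_\epsilon(\|\psi\|_{C^A})$, with $A$ absolute. Now approximate the characteristic function of $[0,1]$ from above and below, with transitions of length $X^{-\delta_0}$.
\end{proof}

\part{Large Moduli}

\section{Complete sums}\label{sec:complete}

\subsection{A counting lemma}

\begin{lemma}\label{lem:count}
Let $Z\subset\A^h_\Z$ be a closed subscheme. Let $d$ be squarefree, and suppose that $Z_{\F_p}$ has codimension at least $k$ for every $p\mid d$. In a box with all sides at least $T\geq1$, the proportion of integer points that lie in $Z$ modulo every $p\mid d$ is $\ll_{Z,\epsilon}d^\epsilon\min(d,T)^{-k}$.
\end{lemma}

\begin{proof}
Project away the last coordinate, split $Z$ according to whether the fibre is finite, and repeat with the two images. This divides $Z$ into constructible sets $Z_I$, for $I\subset\{1,\dots,h\}$. On $Z_I$, each coordinate in $I$ takes $O_Z(1)$ values once the earlier coordinates are fixed. If $Z_I$ has a point modulo some $p\mid d$, then $|I|\geq k$.

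Choose such a set $I_p$ for each $p\mid d$, and let $d_i$ be the product of the $p$ with $i\in I_p$. The corresponding proportion is $\ll d^\epsilon\prod_i\min(d_i,T)^{-1}$. Write $\min(d,T)=d^\theta$. Then $\min(d_i,T)\geq d_i^\theta$ and $\prod_id_i\geq d^k$, which gives the bound.
\end{proof}

\subsection{A four-dimensional family of lines}

Let $p\geq5$, and let $R$ be an \'etale quadratic $\F_p$-algebra with involution $u\mapsto\bar u$. Let $U$ be the variety whose points over a finite extension $\F_q$ are the pairs $z=(\gamma,\lambda)\in(R\otimes\F_q)^2$ with $\gamma$ a unit and $\lambda-1/(4\gamma)\notin\F_q$. For $t\in\F_q$, let $x(z,t)\in V(\F_q)$ be the quadratic map
\[
(u,u_3)\mapsto\gamma u^2+\bar uu_3+(\lambda+t)u_3^2\qquad(u\in R\otimes\F_q,\ u_3\in\F_q),
\]
written in any basis of $R$. Over $\ol\F_p$ it is the pair
\[
A=\gamma_1u_1^2+u_2u_3+(\lambda_1+t)u_3^2,\qquad B=\gamma_2u_2^2+u_1u_3+(\lambda_2+t)u_3^2.
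\]
Its resolvent is $f+tg$, where
\[
f=-\gamma_1\xi_1^3+\gamma_2\xi_2^3-4\gamma_1\gamma_2\xi_1\xi_2(\lambda_1\xi_1-\lambda_2\xi_2),\qquad g=-4\gamma_1\gamma_2\xi_1\xi_2(\xi_1-\xi_2).
\]
The conditions defining $U$ say that $f$ is nonzero at the three roots of $g$. The polynomial $\Delta_z(t):=\Delta(x(z,t))$ has degree $4$. Fix a nontrivial irreducible character $\chi$ of $S_4$.

\begin{lemma}\label{lem:weil}
For all but $O_k(q^{4k})$ tuples $(z_1,\dots,z_{2k})\in U(\F_q)^{2k}$, we have
\[
\sum_{t\in\F_q}\prod_{i=1}^{2k}\chi(x(z_i,t))\ll_kq^{1/2}.
\]
\end{lemma}

\begin{proof}
The quartic cover of the $t$-line attached to $z$ is an open subset of the smooth conic $A=B$, so it is geometrically irreducible. Its resolvent cover $t=-f/g$ is geometrically irreducible of degree $3$. Hence the geometric monodromy group contains $A_4$.

Suppose that $\prod_i\Delta_{z_i}$ has a simple root, say a root of $\Delta_{z_1}$. Inertia there acts on the first cover by an odd permutation, and acts trivially on the others. Its conjugates generate $S_4\times1\times\dots\times1$ in the joint monodromy group. So the tensor product of the $2k$ Artin sheaves has no geometric invariants. It is tame, and Weil's theorem gives the bound.

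There are $O_k(q^{4k})$ monic polynomials of degree $8k$ with no simple root. It is therefore enough to show that the roots of $\Delta_z$ determine $z$ up to $O(1)$ choices. There are $O(1)$ covers of $\P^1$ of degree $3$ branched only at these roots, because the prime-to-$p$ fundamental group of their complement has at most three generators. Such a cover, with a labelling of its three points above $\infty$, determines $f/g$ and hence $z$.
\end{proof}

\subsection{Moments of short sums}

For $\mathbf t\in\F_q^{8k}$, put $S(\mathbf t):=\sum_{z\in U(\F_q)}\prod_{i=1}^{8k}\chi(x(z,t_i))$, which is an integer. The idea of deducing the next statement from moments is due to Xu \cite{Xu}.

\begin{proposition}\label{prop:strat}
For each $k\geq1$ there is a closed subscheme $Z\subset\A^{8k}_\Z$ such that, for all sufficiently large $p$, the fibre $Z_{\F_p}$ has codimension at least $k$, and $S(\mathbf t)\ll_kp^2$ for all $\mathbf t\in\F_p^{8k}$ outside $Z$.
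\end{proposition}

\begin{proof}
Exchanging the order of summation and using Lemma \ref{lem:weil}, we find for every power $q$ of $p$ that
\begin{equation}\label{eq:moment}
\sum_{\mathbf t\in\F_q^{8k}}S(\mathbf t)^{2k}=\sum_{z_1,\dots,z_{2k}}\Bigl(\sum_t\prod_i\chi(x(z_i,t))\Bigr)^{8k}\ll_kq^{12k}.
\end{equation}

For split $R$ the family is defined over $\Z[1/6]$. By the trace formula, $S$ is the alternating sum of the trace functions of finitely many constructible $\ol\Q_2$-sheaves on $\A^{8k}_{\Z[1/6]}$, namely the direct images with compact support of an Artin sheaf. After inverting finitely many primes, we may partition $\A^{8k}$ into finitely many smooth strata of constant relative dimension on which these sheaves are lisse. The sheaves for nonsplit $R$ become isomorphic to these over $\F_{p^2}$, so they are lisse on the same strata. Let $D=O_k(1)$ bound the total rank. Let $Z$ be the closure of the strata of relative dimension at most $7k$.

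Let $\mathbf t\in\F_p^{8k}$ lie outside $Z$, and let $Y/\F_p$ be the connected component of its stratum. Then $Y$ is geometrically irreducible of dimension greater than $7k$. For the rest of this paragraph and the next, $p$ is fixed and $q=p^r\to\infty$. By \eqref{eq:moment} and H\"older's inequality, the mean of $S^2$ over $Y(\F_q)$ is $O(q^{5-1/k})$.

By Deligne \cite[3.3.1, 3.4.1]{De}, the irreducible constituents of our sheaves on $Y$ are pure of integer weights. Take $r\equiv1\pmod{D!}$. A constituent that is not geometrically irreducible is induced from a constant field extension of degree at most $D$, so its trace vanishes on $Y(\F_q)$. Group the others by geometric isomorphism class. On $Y(\F_q)$ we obtain
\[
S=\sum_jc_j(r)\,{\rm tr}\,\mathcal L_j,\qquad c_j(r)=\sum_\alpha\pm\alpha^r,
\]
where the $\mathcal L_j$ are geometrically irreducible, pairwise geometrically nonisomorphic, and pure of weight $0$. There are at most $D$ numbers $\alpha$, and each $|\alpha|$ is an integer power of $p^{1/2}$. By Deligne's theorem the functions ${\rm tr}\,\mathcal L_j$ are asymptotically orthonormal. Therefore $c_j(r)\ll q^{5/2-1/(2k)}$.

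Write $r=1+D!\,\nu$ and collect the terms of $c_j(r)$ with the same value of $\alpha^{D!}$. A combination of distinct exponentials in $\nu$ has the growth rate of its largest nonzero term. So every group with $|\alpha|\geq p^{5/2}$ has $\sum\pm\alpha=0$. Taking $r=1$ gives $|S(\mathbf t)|\leq D^2p^2$.
\end{proof}

Now let $n$ and $\chi_n$ be as in the introduction, let $R=\prod_{p\mid n}R_p$ be an \'etale quadratic algebra over $\Z/n\Z$, and put $U_n:=\prod_{p\mid n}U(\F_p)$.

\begin{corollary}\label{cor:moment}
Let $k\geq2$, $T^k\geq n^2$ and $|a_t|\leq1$. Then
\[
\sum_{z\in U_n}\Bigl|\sum_{t=1}^Ta_t\chi_n(x(z,t))\Bigr|^{8k}\ll_{k,\epsilon}n^{2+\epsilon}T^{8k}.
\]
\end{corollary}

\begin{proof}
Expand the power. For each $\mathbf t$, the sum over $z$ factors over $p\mid n$. It is $\ll n^{2+\epsilon}d^2$, where $d$ is the product of the large primes $p\mid n$ modulo which $\mathbf t$ lies in $Z$. By Lemma \ref{lem:count}, each $d\mid n$ occurs for $\ll d^{-2+\epsilon}T^{8k}$ tuples.
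\end{proof}

\section{Counting coincidences}\label{sec:coll}

Let $\kappa>0$ be small and $N$ large. We write $X\lesssim Y$ for $X\ll_\kappa N^{C\kappa}Y$ with $C$ absolute, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Divisor functions and logarithms are absorbed in this notation. Fix a squarefree $n\leq N^6$ prime to $6$.

\subsection{Pairs of binary quadratic forms}

We write $x\in V(\Z)\cap[-N,N]^{12}$ as $(P,c,\ell)$. The \emph{block} $P=(A',B')$ is the restriction of $x$ to $u_3=0$, while $c=(a_{13},a_{23},b_{13},b_{23})$ and $\ell=(a_{33},b_{33})$. Put $p_{ij}:=(a_{ij},b_{ij})$. Let $D$ be the resultant of $A'$ and $B'$, and let $F:=\Q(\sqrt D)$. The forms
\[
J(u):=(p_{11}\wedge p_{12})u_1^2+2(p_{11}\wedge p_{22})u_1u_2+(p_{12}\wedge p_{22})u_2^2,\qquad M(y):=\disc(y_2A'-y_1B')
\]
have discriminants $4D$ and $16D$. A translation of $(u_1,u_2)$ changes $c$ by a combination of
\begin{equation}\label{eq:Pi}
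(2a_{11},a_{12},2b_{11},b_{12})\quad\mbox{and}\quad(a_{12},2a_{22},b_{12},2b_{22}).
\end{equation}
Let $\Pi^\perp\subset\Z^4$ be the lattice orthogonal to these two vectors. We call $P$ \emph{good} if
\begin{itemize}
\item[(G1)] $|D|\geq N^{4-\kappa}$;
\item[(G2)] every nonzero vector of $\Pi^\perp$ has length at least $N^{1-\kappa}$;
\item[(G3)] $D$ has no square factor larger than $N^{10\kappa}$, and $\#\Cl(F)[3]\leq N^{5\kappa}$.
\end{itemize}
For a good block, $F$ is a quadratic field.

\begin{lemma}\label{lem:good}
All but $O(N^{6-\kappa/4})$ blocks are good.
\end{lemma}

\begin{proof}
As a polynomial in $a_{11}$, $D$ is quadratic with leading coefficient $b_{22}^2$. If $|b_{22}|\geq N^{1-\kappa/4}$, then (G1) fails for $O(N^{1-\kappa/4})$ values of $a_{11}$. This deals with (G1).

A vector of $\Pi^\perp$ is a pair $\pi_1,\pi_2\in\Z^2$ with $2p_{11}\cdot\pi_1=-p_{12}\cdot\pi_2$ and $2p_{22}\cdot\pi_2=-p_{12}\cdot\pi_1$. If just one $\pi_i$ vanishes, then two of the $p_{ij}$ are parallel, which happens for $O(N^5)$ blocks. Otherwise, given $p_{12}$, there are $O(N/|\pi_i^0|)$ choices for $p_{ii}$, where $\pi_i^0$ is the primitive part of $\pi_i$. Summing over $p_{12}$ and over $|\pi_i|\leq N^{1-\kappa}$ gives $O(N^{6-2\kappa+\epsilon})$ blocks failing (G2).

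Assume (G1). The coefficient vectors of $A'$ and $B'$ span a plane, and a primitive plane lattice of covolume $W$ accounts for $O(N^4/W^2)$ blocks. Summing over normal vectors, we see that $O(N^{6-\kappa})$ blocks have $W\leq N^{2-\kappa}$. Discard them. Each $J$ then comes from $O(N^{2\kappa})$ blocks, and by the divisor bound each $D$ comes from $O(N^{2+2\kappa+\epsilon})$ blocks. By Davenport--Heilbronn \cite{DH}, $\#\Cl(F)[3]$ is bounded on average over quadratic fields. So only $O(N^{4-5\kappa})$ integers $D\ll N^4$ fail (G3).
\end{proof}

From now on, all blocks are good and satisfy $(D,n)=1$. Put $H_1:=2N$, and let $H_2$ be a large constant times $N^{2+\kappa}$.

\begin{lemma}\label{lem:block}
To each block one can attach injective homomorphisms $\iota,j_1,j_2:\Z^2\to F$ and a surjective homomorphism $v:\Z^4\to\Z^2$ with the following properties.
\begin{itemize}
\item[{\rm(a)}] Each of $\iota,j_1,j_2$ induces an isomorphism $(\Z/n\Z)^2\to\O_F/n$. For $x=(P,c,\ell)$ we have
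\[
j_1(x(u,1))=\iota(u)^2+\alpha\,\iota(u)+\beta\,\ol{\iota(u)}+j_1(\ell),
\]
where $\beta=j_2(v(c))$, and $\alpha$ depends only on $P$ and $c$.
\item[{\rm(b)}] The map $v$ takes $[-N,N]^4$ into $[-H_2,H_2]^2$, with fibres of size $O(N^{2\kappa})$.
\item[{\rm(c)}] For $i=1,2$, let $Q_i$ be a primitive integral form proportional to $\Nm\circ j_i$. Its largest coefficient is $\approx N^2$.
\item[{\rm(d)}] Given $i$, a field $F$ and an integer $a\neq0$, there are $\lesssim1$ pairs $(P,w)$ such that $P$ has field $F$, $|w|\ll N^6$ and $Q_i(w)=a$.
\end{itemize}
\end{lemma}

\begin{proof}
The two singular members of the pencil $\langle A',B'\rangle$ are conjugate over $F$, and each is a multiple of the square of a linear form. This gives $\iota$ and $j_1$ with $j_1(P(u))=\iota(u)^2$. The forms $\Nm\circ\iota$ and $\Nm\circ j_1$ are proportional to $J$ and $M$. Let $\fa$ and $\fb_1$ be the images of $\iota$ and $j_1$. The primitive norm form of a lattice $L\subset F$ has discriminant $[L\O_F:L]^2\Delta(F)$. By (G3), this index is $\lesssim1$ and prime to $n$ for $L=\fa,\fb_1$. The squares of elements of $\fa$ span a lattice of index at most $2$ in $\fa^2$. Its index in $\fb_1$ is the greatest common divisor of the three determinants in $J$. The square of that index divides $D$, so it too is $\lesssim1$ and prime to $n$.

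Call a linear map \emph{balanced} if the ratio of its largest and smallest singular values is $\lesssim1$, for the usual norm on $F\otimes\R$. We may replace $(\iota,j_1)$ by $(\theta\iota,\theta^2j_1)$ with $\theta\in F^\times$. Since $J$ has coefficients $O(N^2)$ and discriminant $\approx N^4$, weak approximation lets us make $\iota$ balanced and $\fa$ prime to $n$. Rescale $\iota$ by a real number to have determinant $\pm1$. Then $j_1^{-1}$ has norm $\lesssim N$ and determinant $\asymp|D|^{1/2}$ in absolute value. So $j_1$ is balanced as well.

Every $\Q$-linear endomorphism of $F$ is uniquely of the form $u\mapsto\alpha u+\beta\bar u$. This defines a balanced map $c\mapsto(\alpha,\beta)$, and the kernel of $c\mapsto\beta$ is spanned over $\Q$ by the vectors \eqref{eq:Pi}. Let $v(c)$ be the pair of inner products of $c$ with a reduced basis of $\Pi^\perp$. Then $\beta=j_2(v(c))$ for a unique $j_2$. The lattice $\Pi^\perp$ has covolume $O(N^2)$. By (G2), its reduced basis has lengths between $N^{1-\kappa}$ and $O(N^{1+\kappa})$, so $j_2$ is balanced. The kernel of $v$ has the same covolume, which is $\gg N^{2-2\kappa}$, and it contains the vectors \eqref{eq:Pi}. This proves (b).

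Let $a_1,a_2$ be a basis of $\fa$, and put $\partial:=\bar a_1a_2-a_1\bar a_2$. The group ${\rm Hom}(\fa,\fb_1)$ is spanned by the maps $u\mapsto b(\bar au-a\bar u)/\partial$ with $a\in\fa$ and $b\in\fb_1$. So the image of $j_2$ is $\fb_2=\partial^{-1}\fa\fb_1$. This completes (a). The multiplier ring of $\fb_2$ contains that of $\fa$. Hence both $Q_i$ have discriminant $\approx N^4$ in absolute value, and (c) follows because the $j_i$ are balanced.

For (d), let $\mathcal G$ be the group of pairs $(\mathfrak A,\tau)$, with $\mathfrak A$ a fractional ideal of $F$ and $\tau\in\R$, modulo the pairs $(\theta\O_F,-\log|\theta/\bar\theta|)$. A \emph{cell} is the image of $\{\mathfrak A\}\times I$ for an interval $I$ of length $1$. Put $[L]:=(L\O_F,0)$.

Each cell contains $[\fa]$ for $\lesssim1$ blocks. Indeed, after rescaling by some $\theta$ with $|\theta/\bar\theta|\asymp1$, the ideal $\fa\O_F$ is fixed. There are then $\lesssim1$ choices for the lattices $\fa$ and $\fb_1$, and each has $\lesssim1$ balanced bases. These determine $P$.

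Next, $[\fb_i]-(i+1)[\fa]$ takes $\lesssim1$ values. Multiplication by $i+1$ on $\mathcal G$ has kernel of order at most $3\,\#\Cl(F)[i+1]$, which is $\lesssim1$ by genus theory and (G3). So each cell contains $[\fb_i]$ for $\lesssim1$ blocks.

Finally, suppose that $Q_i(w)=a$, and put $\omega=j_i(w)$. Then $\omega\O_F=\mathfrak n\fb_i\O_F$ for one of the $\lesssim1$ integral ideals $\mathfrak n$ of norm $|a|$. Thus $[\fb_i]=(\mathfrak n^{-1},\log|\omega/\bar\omega|)$, and $\log|\omega/\bar\omega|\ll\log N$ since $j_i$ is balanced and $|a|\geq1$. So $[\fb_i]$ lies in one of $\lesssim1$ cells. Given $P$ and $\mathfrak n$, there are $O(\log N)$ possible generators $\omega$.
\end{proof}

Taking $w=(1,0)$ in (d), we see that each field belongs to $\lesssim N^2$ blocks.

\subsection{Lattices attached to two blocks}

Fix an \'etale quadratic algebra $R$ over $\Z/n\Z$. We consider only blocks with $\O_F/n\cong R$, and fix such an isomorphism for each. Let $P$ and $P^*$ be two blocks. Objects attached to $P^*$ carry a star. Fix $i\in\{1,2\}$, and write $j,Q,H$ for $j_i,Q_i,H_i$.

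For $d\mid n$, let $\mathcal M_d^+$ be the lattice of integer $2\times2$ matrices $\Omega$ with $j\circ\Omega\equiv\theta j^*\pmod d$ for some $\theta\in R$. Define $\mathcal M_d^-$ in the same way, with $\ol{j^*}$ in place of $j^*$. Let $\mu(d)$ be the least length of a nonzero element of either lattice, and put
\[
\nu_i=\nu_i(P,P^*):=\max_{e\mid n}\frac1{e^{1/2}\mu(n/e)}\leq1.
\]
Both lattices have covolume $d^2$. Under the pairing ${\rm tr}(\adj(\Omega)\Omega')$, the dual of $\mathcal M_d^+$ is $d^{-1}\mathcal M_d^-$. So the last successive minimum of $\mathcal M_d^+$ is $O(d/\mu(d))$, and the product of the first three is $\gg d\mu(d)$. It follows that
\begin{equation}\label{eq:Mcount}
\#\{\Omega\in\mathcal M_d^+:0<|\Omega|\leq E\}\ll\bigl(E/\mu(d)+E^2/d\bigr)^2.
\end{equation}

\begin{lemma}\label{lem:nu}
For $0\leq a\leq6$, the sum of $\nu_i(P,P^*)^a$ over the pairs with $F\neq F^*$ is $\lesssim N^{12}n^{-a/3}$.
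\end{lemma}

\begin{proof}
We claim that $\lesssim N^{12}E^6/d^2$ of these pairs have $\mu(d)\leq E$, for $1\leq E\leq N^6$. Granting this, $\lesssim N^{12}E^6/n^2$ pairs have $\nu_i\geq1/E$. The lemma follows by summing over dyadic $E\leq n^{1/3}$.

Let $\Omega\in\mathcal M_d^\pm$ with $0<|\Omega|\leq E$. Suppose first that $\det\Omega\neq0$, and put $Q':=Q\circ\Omega$. Taking norms shows that $Q'$ is a multiple of $Q^*$ modulo $d$. The two forms are linearly independent, since $F\neq F^*$. By Lemma \ref{lem:block}(d), they determine $(P,P^*)$ up to $\lesssim1$ choices. View them in $\Z^3$, and write $Q'\times Q^*=hw$ with $w$ primitive and $|w|\asymp W$. Then $d\mid h$ and $0<|h|\lesssim N^4E^2/W$. There are $\lesssim W^2N^4$ orthogonal pairs $(w,Q^*)$ of primitive vectors, as one sees by choosing the shorter vector first. There are $\lesssim N^4E^2/(Wd)$ values of $h$. Then $Q'$ is determined modulo $\Z Q^*$, which leaves $\lesssim E^2$ choices. The total is $\lesssim WN^8E^4/d$, and $W\lesssim N^4E^2/d$. This gives the claim for such $\Omega$.

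Now let $\det\Omega=0$, and let $e$ be the greatest common divisor of $d$ and the entries of $\Omega$. Let $w$ and $w^*$ be primitive vectors spanning the image and the kernel of $\Omega$, so that $|w||w^*|\ll E/e$. Modulo each prime dividing $d/e$, the element $\theta$ is a nonzero zero divisor. Hence $d/e$ divides the nonzero integers $Q(w)$ and $Q^*(w^*)$. There are $O(N^4)$ fields, so by Lemma \ref{lem:block}(d) there are $\lesssim N^6W^2e/d$ choices of $(P,w)$ with $|w|\asymp W$. The same holds for $(P^*,w^*)$. The total is $\lesssim N^{12}E^2/d^2$.
\end{proof}

Call $w\in\Z^2\cap[-H_i,H_i]^2$ \emph{long} if its primitive part has length at least $N^{i-4\kappa}$. For $\rho\in R^\times$, put
\[
\Lambda_i(\rho):=\{(w,w^*)\in\Z^4:j_i(w)=\rho\,j_i^*(w^*)\mbox{ in }R\},
\]
and let $r_i(\rho)$ be the number of its points in $[-H_i,H_i]^4$. We consider only those $\rho$ of the form $j_i(w)/j_i^*(w^*)$, where $w,w^*$ are long and have unit images. Call such a $\rho$ \emph{planar} if the points counted by $r_i(\rho)$ span a plane.

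\begin{lemma}\label{lem:r}
Let $n\geq N^{5/2}$. If $\rho$ is not planar, then $r_i(\rho)\lesssim1+H^3/n$. If $\rho$ is planar, then $r_i(\rho)\ll H^2\nu_i$. For $B\geq1$, the number of planar $\rho$ with $r_i(\rho)\geq B$ is
\[
\lesssim\Bigl(\frac{H^2\nu_i}B+\frac{H^4}{B^2n}\Bigr)^2.
\]
\end{lemma}

\begin{proof}
If the points lie on a line, there are $\lesssim1$ of them, because one of them has long components. The lattice $\Lambda_i(\rho)$ has covolume $n^2$, and the wedge product of any three of its vectors is divisible by $n$. So if the points span a space of dimension at least $3$, there are $O(H^3/n+H^4/n^2)=O(H^3/n)$ of them.

Let $\rho$ be planar with $r_i(\rho)\geq B$. Let $L$ and $L_0$ be the intersections of the plane with $\Lambda_i(\rho)$ and with $\Z^4$. Since $L$ contains a point with unit images, it determines $\rho$, and $e:=[L_0:L]$ divides $n$. The covolume of $L_0$ is $O(H^2/(eB))$. Write a basis of $L_0$ as the columns of a $4\times2$ matrix with upper half $\Gamma$ and lower half $\Gamma^*$. Then $j\circ\Gamma\equiv\rho\,j^*\circ\Gamma^*\pmod{n/e}$, so
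\[
\Omega:=\Gamma\,\adj(\Gamma^*)\in\mathcal M_{n/e}^+.
\]
Up to sign, the Pl\"ucker coordinates of $L_0$ are $\det\Gamma$, $\det\Gamma^*$ and the entries of $\Omega$. In particular $|\Omega|\ll H^2/(eB)$.

If $\det\Gamma=0$, the first components of the points of $L$ are multiples of one long primitive vector. A combination of two points of the box, with coefficients $\lesssim1$, is then a nonzero vector $(0,w^*)\in L$ with $|w^*|\lesssim H$. But $n\mid w^*$, which contradicts $n\geq N^{5/2}$. The same argument applies to $\Gamma^*$. So $\det\Omega=\det\Gamma\det\Gamma^*$ is nonzero, and $\Omega$ determines $L_0$ up to $\lesssim1$ choices.

Now $\mu(n/e)\leq|\Omega|$ gives $B\ll H^2\nu_i$. Each $L_0$ has $\lesssim e$ sublattices of index $e$. By \eqref{eq:Mcount}, the number of $\rho$ is
\[
\lesssim\sum_{e\mid n}e\Bigl(\frac{H^2}{eB\mu(n/e)}+\frac{H^4}{eB^2n}\Bigr)^2,
\]
which gives the stated bound.
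\end{proof}

\subsection{The map to $U_n$}

Let $\mathcal Y$ be the set of primitive vectors $y\in[N^{1-2\kappa},2N^{1-2\kappa}]^2$. We regard $y$ as the element $(y_1u_3^2,y_2u_3^2)$ of $V(\Z)$. Then $\Res(x+ty)=f+tg$, where $f=\Res(x)$ and
\[
g=-(y_1\xi_1-y_2\xi_2)\,\disc(A'\xi_1-B'\xi_2).
\]
Let $\mathcal D(x,y)$ be the product of $\disc(g)=16DM(y)^2$ and the resultant of $f$ and $g$. The family in \S\ref{sec:complete} shows that this polynomial is nonzero modulo every $p\geq5$.

Call $(x,y)$, with $y\in\mathcal Y$, \emph{regular} if $P$ is good, $v(c)$ is long, $\mathcal D(x,y)$ is prime to $n$, and $\O_F/n\cong R$. For such a pair, $j_1(y)$ is a unit in $R$. So is $\beta$: if a component of $\beta$ vanished modulo $p$, the corresponding component of the form in Lemma \ref{lem:block}(a) would be a singular member of the pencil at a root of $g$. In that lemma, substitute $\iota(u)=\theta u'-\alpha/2$ with $\bar\theta=j_1(y)/\beta$, and divide by $j_1(y)$. This shows that, for every $t$, the element $x+ty$ is equivalent modulo $n$ to $x(z,t)$, where $z=z(x,y)=(\gamma,\lambda)$ is given by
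\begin{equation}\label{eq:z}
\gamma=\frac{\ol{j_1(y)}^{\,2}}{\bar\beta^2j_1(y)},\qquad\lambda=\frac{j_1(\ell)-\alpha^2/4-\beta\bar\alpha/2}{j_1(y)}.
\end{equation}
We have $z\in U_n$, since $f$ and $g$ have no common root modulo any $p\mid n$.

\begin{proposition}\label{prop:coll}
Let $0<\eta\leq1$ and $N\leq n\leq N^{6-\eta}$. The number of regular $(x,y),(x^*,y^*)$ with $z(x,y)=z(x^*,y^*)$ is $\lesssim N^{28-2\eta/3}/n^2$.
\end{proposition}

\begin{proof}
Suppose first that $n\leq N^{5/2}$. Choose $x,y,P^*,y^*$ in $O(N^{22})$ ways. By \eqref{eq:z} there are $\lesssim1$ values of $\beta^*$ in $R$, hence $\lesssim(1+N^2/n)^2$ values of $c^*$, and then $O(1)$ values of $\ell^*$. The total is $\lesssim N^{27}/n^2$.

Now let $n\geq N^{5/2}$, and put $Y:=N^6/n$, so that $N^\eta\leq Y\leq N^{7/2}$. Fix $P$ and $P^*$, and put $\rho_1=j_1(y)/j_1^*(y^*)$ and $\rho_2=\beta/\beta^*$. The equation $\gamma=\gamma^*$ says that $\bar\rho_2^{\,2}=\bar\rho_1^{\,2}/\rho_1$. Both sides are homomorphisms of $R^\times$ with kernels of size $\lesssim1$, so each of $\rho_1,\rho_2$ determines the other up to $\lesssim1$ choices. Once $y,y^*,c,c^*$ are chosen, the equation $\lambda=\lambda^*$ puts $(\ell,\ell^*)$ in a coset of $\Lambda_1(\rho_1)$. So the number of coincidences with these blocks is
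\[
\lesssim\sum_{(\rho_1,\rho_2)}r_1(\rho_1)^2\,r_2(\rho_2),
\]
and the sum has $\lesssim N^4$ terms. We bound it with Lemma \ref{lem:r}.

The nonplanar $\rho_2$ contribute $\lesssim N^4Y$ to $\sum r_2(\rho_2)$. The planar $\rho_2$ with $r_2(\rho_2)\asymp B$ contribute
\[
\lesssim B\min\Bigl(N^4,\ \frac{N^8\nu_2^2}{B^2}+\frac{N^{16}}{B^4n^2}\Bigr)\leq N^6\nu_2+N^4Y^{1/2}.
\]
We use these bounds when $\rho_1$ is not planar. For the other terms, the sum of $r_1(\rho_1)^2$ over planar $\rho_1$ is $\lesssim N^4\nu_1^2+N^8/n^2$, and always $r_2(\rho_2)\lesssim Y+N^4\nu_2$. Altogether the pair $(P,P^*)$ contributes
\begin{equation}\label{eq:pair}
\lesssim(1+N^3/n)^2(N^4Y+N^6\nu_2)+(N^4\nu_1^2+N^8/n^2)(Y+N^4\nu_2).
\end{equation}
Note that $(1+N^3/n)^2\ll\min(N,Y^{1/3})$.

There are $\lesssim N^8$ pairs with $F=F^*$. Using $\nu_i\leq1$, we see that they contribute $\lesssim N^{16}Y$. For the other pairs, Lemma \ref{lem:nu} and H\"older's inequality allow us to replace each $\nu_i$ in \eqref{eq:pair} by $n^{-1/3}=Y^{1/3}/N^2$. They contribute
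\[
\lesssim N^{12}\bigl(N^4Y^{4/3}+(Y^{2/3}+Y^2/N^4)(Y+N^2Y^{1/3})\bigr)\ll N^{16}Y^{4/3}.
\]
Finally, $N^{16}Y^{4/3}=N^{28}n^{-2}Y^{-2/3}$, and $Y\geq N^\eta$.
\end{proof}

\section{Completing the count}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:short}}

Let $\kappa$ be a small absolute multiple of $\eta$. Put $T:=\lceil N^\kappa\rceil$ and $k:=\lceil12/\kappa\rceil$. We choose $\delta$ last, small in terms of $\kappa$ and $k$. Note that $|\chi_n|\ll N^\epsilon$.

Replacing $x$ by $x+ty$ in the summand, with $1\leq t\leq T$ and $y\in\mathcal Y$, changes our sum by $O(N^{12-\kappa+\epsilon})$. Average over $t$ and $y$. It then suffices to show that
\begin{equation}\label{eq:large}
\Bigl|\sum_{t=1}^Tw(x+ty)\chi_n(x+ty)\Bigr|>TN^{-2\delta}
\end{equation}
holds for a proportion $O(N^{-2\delta})$ of the $\asymp N^{14-4\kappa}$ pairs $(x,y)\in[-N,N]^{12}\times\mathcal Y$.

By Lemma \ref{lem:good} we may assume that $P$ is good. The map $v$ does not depend on the modulus. By Lemma \ref{lem:block}(b), only $O(H_2N^{2-4\kappa}N^{2\kappa})=O(N^{4-\kappa})$ vectors $c$ have $v(c)$ not long, and we discard these. By Lemma \ref{lem:count} we may also assume that $d:=\gcd(\mathcal D(x,y),n)$ is at most $N^{3\delta}$. Put $n':=n/d\geq N$. There are $O(N^\epsilon)$ possibilities for $d$ and for the algebra $R=\O_F/n'$, and we fix one. Our pairs are now regular for the modulus $n'$.

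The sum in \eqref{eq:large} equals $\sum_ta_t\chi_{n'}(x(z,t))$, where $z=z(x,y)$ and $a_t=w(x+ty)\chi_d(x+ty)$. The sequence $(a_t)$ depends only on $(x,y)$ modulo $dr$, so there are at most $N^{56\delta}$ such sequences. Apply Corollary \ref{cor:moment} to each of them. We find that \eqref{eq:large} forces $z(x,y)$ into a subset of $U_{n'}$ of size
\[
\ll n'^2N^{(16k+57)\delta}.
\]
By the Cauchy--Schwarz inequality and Proposition \ref{prop:coll}, the number of regular pairs mapping into this subset is
\[
\lesssim N^{14-\eta/3+(8k+29)\delta}.
\]
For our choices of $\kappa$ and $\delta$, this is $O(N^{14-4\kappa-3\delta})$. $\Box$

\subsection{Proof of Theorem \ref{thm:range}}

Assume that $\eta\leq1/2$ and that $X$ is large. Let $\delta_1$ be the exponent given by Theorem \ref{thm:short} for this $\eta$. Put $\theta:=\min(\delta_1/100,1/200)$ and $\theta':=\theta/100$. We may assume that $\Sigma_\infty$ consists of a single algebra.

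\medskip\noindent{\bf Expanding the conditions.}
For a quartic $\Q_p$-algebra $K$, let $\chi(K)$ be the value of $\chi$ at Frobenius if $K$ is unramified, and $0$ otherwise. For $p\mid m$ with $p\geq5$, the characteristic function of $\Sigma_p$ has the form
\[
\kappa_p+\sum_{\chi\neq1}\kappa_{p,\chi}\,\chi+w_p,
\]
where $w_p$ is supported on ramified algebras, and $w_p$ and the coefficients are bounded by $1$. For $v\in\{2,3,\infty\}$, let $w_v$ be the characteristic function of $\Sigma_v$. Multiplying out gives $O(X^\epsilon)$ weights
\[
W=w_\infty\cdot\chi_n\cdot\prod_{p\mid6e}w_p,\qquad ne\mid m,\quad(ne,6)=1.
\]
Define $N_W(X)$ and $C_1(W)$ by linearity. It suffices to prove the theorem for each $W$. By \eqref{eq:C1} and the orthogonality of characters, $C_1(W)=0$ if $n>1$, and $C_1(W)\ll e^{-1+\epsilon}$ in any case.

If $n\leq X^{1/7}$ and $e\leq X^\theta$, then $W$ is a combination, with coefficients $O(X^\epsilon)$, of $O(X^\epsilon)$ collections with $\fq\ll n^6e^8$. Corollary \ref{cor:sharp} applies to them. In the remaining cases $C_1(W)\ll X^{-\theta+\epsilon}$, and we show that $N_W(X)\ll X^{1-\theta'+\epsilon}$.

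\medskip\noindent{\bf Passing to rings.}
The fields correspond to the maximal $G(\Z)$-orbits on $V(\Z)$ with Galois group $S_4$. We detect maximality at the primes not dividing $6e$ by inclusion and exclusion. By \eqref{eq:nak}, \eqref{eq:unif} and $a_1\leq6$, there are $O(X^{1+\epsilon}/q^2)$ orbits with $0<|\Delta|\leq X$ that are nonmaximal at every prime dividing such a squarefree $q$. So the terms with $q>X^{\theta'}$ contribute $O(X^{1-\theta'+\epsilon})$.

Each other term is a sum of $w(x)\chi_n(x)$ over the $S_4$-orbits of the given signature with $|\Delta(x)|\leq X$. Here $|w|\leq1$, $w$ is periodic modulo an integer $r\ll e^2q^2$, and $w(x)=0$ unless $e\mid\Delta(x)$. We claim that each such sum is $O(X^{1-2\theta'+\epsilon})$, which will finish the proof.

\medskip\noindent{\bf Passing to boxes.}
By Bhargava's averaging method \cite[\S2]{B4}, the sum is a constant multiple of
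\[
\int_{g\in\mathcal F}\ \sum_{x\in g\mathcal B}w(x)\chi_n(x)\,dg.
\]
Here $\mathcal F$ is a fundamental domain for $G(\Z)\backslash G(\R)$, $\mathcal B$ is a fixed compact semialgebraic set on which $|\Delta|\geq1$, and $x$ runs over integral $S_4$-points of the given signature with $|\Delta(x)|\leq X$. We use the coordinates $\lambda,t,s_1,s_2$ of \cite[\S3.2]{ST1}, in which $dg$ carries the factor $t^{-2}s_1^{-6}s_2^{-6}$. Only $1\ll\lambda\ll X^{1/12}$ contributes. On $g\mathcal B$, the coordinate $a_{11}$ has the smallest range, and the largest range is $O(\lambda ts_1^2s_2^4)$.

The $S_4$-points with $a_{11}=0$ contribute $O(X^{11/12+\epsilon})$, by \cite[Lemma 11]{B4}. The set $g\mathcal B$ contains $O(\lambda^{12})$ integer points with $a_{11}\neq0$. So the region $\max(t,s_1,s_2)>X^{\theta'}$ contributes $O(X^{1-2\theta'+\epsilon})$. The remaining region has measure $O(\log X)$. On it, $x$ ranges over a semialgebraic set of bounded complexity inside $[-N,N]^{12}$, where $N\asymp X^{1/12+7\theta'}$. By the quantitative Hilbert irreducibility theorem \cite{Co}, only $O(N^{23/2}\log N)$ points of this box fail to have group $S_4$. So we may drop that condition.

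If $e>X^\theta$, then Lemma \ref{lem:count} for the hypersurface $\Delta=0$ bounds the inner sum by $O(N^{12}X^{-\theta+\epsilon})$. Otherwise $X^{1/7}<n\leq X^{1/2-\eta}$, so that $N^{3/2}\leq n\leq N^{6-\eta}$ and $r\leq N^{\delta_1}$. Theorem \ref{thm:short} then gives the same bound. Since $N^{12}X^{-\theta}\ll X^{1-16\theta'}$, the claim follows. $\Box$

\end{document}
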